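\documentclass[11pt]{article}

\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\pa}{\partial}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ls}{\lesssim}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\qed}{\hfill$\square$\medskip}

\begin{document}

\title{Finite time collision of sharp fronts\\ for the $\al$-patch model with $1<\al<2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the contour dynamics of the generalized QG equation for $1<\al<2$, where the velocity is
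more singular than in QG. For every such $\al$ and every $k$ we construct three disjoint periodic
fronts in the plane, of class $C^k$ and with arbitrarily small slope, which collide in finite time.
There is no forcing. The curvature blows up at the collision, while the fronts stay bounded in
$C^{1,\frac{\al-1}{3-\al}}$.
\end{abstract}


\section{Introduction}

The $\al$-system is the family of active scalar equations
\begin{equation}\label{system}
\begin{array}{l}
\theta_t+u\cdot\nabla\theta=0,\quad x\in\R^2,\\[1mm]
u=\nabla^\bot\psi=(-\pa_{x_2}\psi,\pa_{x_1}\psi),\qquad \theta=-(-\Delta)^{1-\al/2}\psi,\qquad 0<\al<2.
\end{array}
\end{equation}
It tends to the 2-D Euler equation as $\al\to0$, and for $\al=1$ it is the QG equation \cite{CMT}. If
$\theta$ is piecewise constant, the unknowns are the curves across which it jumps, called sharp
fronts or patch boundaries.

Rodrigo \cite{Rodrigo} solved the problem locally in time for smooth periodic QG fronts. Gancedo
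\cite{Gancedo} obtained local existence in Sobolev spaces for $0<\al\leq1$, and Chae, Constantin,
C\'ordoba, Gancedo and Wu \cite{CCCGW} did so for $1<\al<2$. See \cite{GP} for lower regularity and
\cite{HSZ} for two interacting fronts. The argument of \cite{Gancedo} follows two quantities: a
Sobolev norm, and the arc-chord constant, which measures how close different pieces of the contour
come to each other. Both are controlled only for a short time. The simulations of C\'ordoba,
Fontelos, Mancho and Rodrigo \cite{CFMR} and of Scott and Dritschel \cite{SD} suggest that both can
become infinite, through a collision with unbounded curvature. Whether this happens is the basic
question left by the local theory.

A collision of two arcs which keep enough regularity is impossible (see \cite{GS}, \cite{KL},
\cite{JZ1}). On the half-plane, Kiselev, Ryzhik, Yao and Zlato\v s \cite{KRYZ} proved blow-up for
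$\al<1/12$, in the normalization \eqref{system}. The range was enlarged to $\al<1/3$ in \cite{GP}, and
Zlato\v s \cite{Z} reached $\al\leq1/2$ for smooth solutions. Jeon and Zlato\v s \cite{JZ2} carried the
scenario to the plane for $\al\leq1/3$. In these examples the patches touch the wall, or each other,
from the initial time.

For $1<\al<2$, small localized perturbations of one flat front are global, by a theorem of C\'ordoba,
G\'omez-Serrano and Ionescu \cite{CGI}. The work closest to ours is that of G\'omez-Serrano and
Pasquariello \cite{GSP}, who found self-similar fronts forming a corner for $7/4<\al<2$. Their
interface is an unbounded graph with an oscillating tail, whose dispersive focusing produces the
corner, and it lies outside the Sobolev classes of the local theory. We know of no earlier
singularity for $\al>1$ from data in such classes, with or without a wall.

In this paper we prove that regular disjoint fronts can collide, for every $1<\al<2$. We take
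$\theta$ odd in $x_2$, with
\begin{equation}\label{temperature}
\theta(x_1,x_2,t)=\left\{\begin{array}{cl}
\theta_1,&0<x_2<f(x_1,t),\\
\theta_2,&x_2>f(x_1,t),
\end{array}\right.\qquad \theta_1>0,\quad\theta_2=(1-2^{\al-1})\theta_1,
\end{equation}
where $f>0$ is periodic. Thus there are three fronts in the plane, $x_2=0$ and $x_2=\pm f$.
Equivalently, there is one front in the half-plane, at a positive distance from the wall. For each
$k$, Theorem \ref{main} gives a $C^k$ solution of small slope such that
$$
f(x,t)\approx\big((T-t)^N+|x-x_0(t)|\big)^{\frac{2}{3-\al}}
$$
for a large integer $N$. The fronts meet tangentially at time $T$ and the curvature blows up. A
$C^{1,\gamma}$ norm stays bounded, so this is a splash in the sense of \cite{JZ1}. For $\al>5/3$ even
the $H^2$ norm stays bounded. The odd symmetry and the value of $\theta_2/\theta_1$ are essential
to the proof, and the regularity we obtain is arbitrarily high but finite. We make no claim for
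$\al\leq1$ or for a single bounded patch.

The choice of $\theta_2$ cancels the leading interaction between nearby fronts. A thin gap then obeys,
to first approximation, a KdV equation with degenerate dispersion from the family of Cooper, Shepard
and Sodano \cite{CSS} (see also \cite{RH}, \cite{GHM}). That equation has traveling waves with a neck of
any length $L$, which tend to a cusp as $L\to0$. Away from the neck, a small change of $L$ just slides
the two halves of the cusp. We take $L=(T-t)^N$ and adjust the rest of the front so that it produces
this sliding. The error is removed with an energy estimate which loses no power of $L$, because
waves cross the neck much faster than the neck shrinks.

Several ideas come from dispersive equations. Concentrating a stationary profile at a prescribed
polynomial rate, at the price of finite regularity, goes back to Krieger, Schlag and Tataru
\cite{KST}. Solving from the singular time by compactness goes back to Merle \cite{Merle}. The
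estimate at the neck rests on Kato's smoothing identity \cite{Kato}, with a weight fitted to the
profile as in the virial estimates of Martel and Merle \cite{MM}.


\section{The equation for the fronts}

Throughout the paper $1<\al<2$, $\T=\R/2\pi\mathbb{Z}$, and
\begin{equation}\label{exponents}
\begin{gathered}
n=3-\al,\qquad m=\frac n2\in(\tfrac12,1),\qquad p=\frac1m\in(1,2),\\
\de_0=(p-1)(\al-1)=2p-1-\al\in(0,1),\qquad \de=\de_0/10.
\end{gathered}
\end{equation}
We fix an even smooth function $0\leq\chi\leq1$, equal to $1$ on $[-\frac12,\frac12]$ and supported in
$[-1,1]$. Formulas containing $x\in\T$ refer to $|x|\leq\pi$. We write $\tilde x=x-z$ and
$\tilde v=v(\tilde x)$. Double integrals are over $x\in\T$, $z\in\R$, and $\ip{\cdot}{\cdot}$ is the
product of $L^2(\T)$. Let
$$
\Gamma(z,r)=|z|^{-\al}-(z^2+r^2)^{-\al/2},\qquad G(z,a,b)=\Gamma(z,a+b)-\Gamma(z,a-b).
$$
The function $G$ is positive for $a,b>0$. For bounded $\theta$, odd in $x_2$, the Riesz potential in
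\eqref{system} is the absolutely convergent integral
\begin{equation}\label{stream}
\psi(x_1,x_2)=-c_\al\int_\R\int_0^\infty G(z,x_2,w)\,\theta(x_1-z,w)\,dw\,dz,\qquad c_\al>0.
\end{equation}
The integral of $G(z,a,w)$ in $z$ is a constant times $|a-w|^{1-\al}-(a+w)^{1-\al}$. Hence, for the
flat front $f\equiv a$, the value of $\psi$ at height $a$ is a multiple of
$(2-2^{2-\al})\theta_1+2^{2-\al}\theta_2$. This vanishes by \eqref{temperature}. For a general front
we subtract the flat configuration with $a=f(x)$, and find
$$
\psi(x,f(x))=c_\al(\theta_1-\theta_2)\int_\R\int_{\tilde f}^{f}G(z,f,w)\,dw\,dz.
$$
The contour equation is
\begin{equation}\label{contour}
f_t(x,t)=\pa_x\big[\psi(x,f(x,t),t)\big].
\end{equation}
It is invariant under $(x,t)\mapsto(-x,-t)$.

We now scale out the slope. Define $\varsigma>0$ by $\int_\R z^2\Gamma(z,2r)\,dz=2\varsigma r^n$. For
$0<h\leq1$ set
\begin{gather*}
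G_h(z,a,b)=\frac{G(z,ha,hb)}{\varsigma h^n},\\
F(z,a,b)=\int_b^aG_h(z,a,w)\,dw,\qquad W(z,a,b)=\frac14\int_b^a\!\int_b^aG_h(z,v,w)\,dv\,dw,\\
\Psi[R](x)=\int_\R F(z,R,\tilde R)\,dz,\qquad \cE[R]=\iint W(z,R,\tilde R)\,dz\,dx.
\end{gather*}
Then $D\cE[R]v=\ip{\Psi[R]}{v}$. We write $f=hR$, multiply time by the positive constant
$c_\al(\theta_1-\theta_2)\varsigma h^n$, and pass to a frame moving with an arbitrary velocity $V(t)$.
Equation \eqref{contour} becomes
\begin{equation}\label{equation}
R_t=\pa_x\Phi[R],\qquad \Phi[R]=V(t)R+\Psi[R].
\end{equation}
The linearization $H=D\Phi[R]$ is symmetric. Since $\pa_bF=-G_h$, it has the form
\begin{equation}\label{H}
Hv=\int_\R G_h(z,R,\tilde R)(v-\tilde v)\,dz+(H1)\,v.
\end{equation}


\section{Weak solutions with three fronts}

We check that \eqref{contour} describes solutions of \eqref{system} in the whole plane.

\begin{defi}
A bounded function $\theta$, odd in $x_2$, is a weak solution of \eqref{system} if the velocity
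$u=\nabla^\bot\psi$ given by \eqref{stream} is locally integrable and
$$
\int_0^T\!\int_{\R^2}\theta\,(\varphi_t+u\cdot\nabla\varphi)\,dx\,dt=0
\qquad\mbox{for all }\varphi\in C^\infty_c(\R^2\times(0,T)).
$$
\end{defi}

\begin{prop}
Let $f\in C^3(\T\times(0,T))$ be positive. Then \eqref{temperature} is a weak solution if and only if
$f$ satisfies \eqref{contour}.
\end{prop}

Proof: The function $\psi$ is continuous and vanishes on $x_2=0$. At distance $d$ from the fronts
$|\nabla\psi|\leq Cd^{1-\al}$, which is locally integrable. Green's formula on
$\Omega(t)=\{0<x_2<f\}$ gives
$$
\int_0^T\!\int_{\Omega(t)}(\varphi_t+u\cdot\nabla\varphi)\,dx\,dt
=\int_0^T\!\int_\R\varphi(x,f,t)\,\big(\pa_x[\psi(x,f,t)]-f_t\big)\,dx\,dt.
$$
The same integral over the whole upper half-plane is zero. The lower half-plane is treated by
reflection. \qed


\section{Local well-posedness for $1<\al<2$}

We need the local theory for \eqref{equation} with a source,
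\begin{equation}\label{forced}
R_t=\pa_x(\Phi[R]+g),\qquad R(x,0)=R_0(x),
\end{equation}
where $V$ and $g$ are smooth. We include the proof, since its estimates are used again later. We
write $R_{jk}=\pa_t^j\pa_x^kR$, $s=(\al-1)/2$, and $Z_J=1+\sum_{j+k\leq J}\|R_{jk}\|_{H^s}$.

\begin{thm}\label{local}
Let $R_0\in H^{11}(\T)$ be positive. Then \eqref{forced} has a positive solution in
$C^3(\T\times[0,T])$ for some $T>0$, and positive $C^3$ solutions are unique. If $R_0$ is smooth, the
solution is smooth, and it continues as long as $Z_5$ and $1/\min R$ stay bounded.
\end{thm}

We first bound the derivatives of $\cE$, in a form which allows for a thin neck. For $0<L\leq1$ let
$$
\rho=\big(L^2+\sin^2(x/2)\big)^{1/2}\approx L+|x|,\qquad
K(x,z)=\min\{|z|^{-\al},\rho^{2p}|z|^{-2-\al}\}.
$$
We have $|\rho_x|\leq\frac12$ and, because $pn=2$,
\begin{equation}\label{moment}
\int_\R Kz^2\,dz\ls\rho^2.
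\end{equation}
For $0<\gamma\leq\de$ let $\sigma=(L/\rho)^\gamma$. We use the norms
\begin{gather*}
\|v\|_E^2=\int v^2+\iint_{|z|\leq\rho}K(v-\tilde v)^2,\qquad
\|v\|_\sigma^2=\int\sigma v^2+\iint_{|z|\leq\rho}\sigma K(v-\tilde v)^2,\\
|v|_*=\sup\rho^{-p}(|v|+\rho|v_x|),
\end{gather*}
and denote by $E^*$ the dual of $E$. By \eqref{moment},
\begin{equation}\label{multiplier}
\|bv\|_E\ls\sup(|b|+\rho|b_x|)\,\|v\|_E.
\end{equation}
Also $\|v\|_E\ls\|v\|_{H^1}$, and on sets away from $x=0$ the norm of $E$ controls that of $H^s$.
Implicit constants never depend on $L$. They may depend on $h$, except where we say otherwise.

\begin{lemma}\label{multi}
Let $R\approx\rho^p$ and $|R|_*\ls1$. Then, for $l\geq0$,
\begin{equation}\label{m1}
|D^{l+2}\cE[R](u_1,u_2,v_1,\dots,v_l)|\ls\|u_1\|_E\|u_2\|_E\,|v_1|_*\cdots|v_l|_*.
\end{equation}
If $\phi$ is periodic and $|\phi_x|\ls1$, the same bound holds for
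$$
\cE^\phi[R]=\iint\big((\phi-\tilde\phi)\pa_zW+(\phi_x+\tilde\phi_x)W\big)(z,R,\tilde R)\,dz\,dx.
$$
If $|v|+\rho|v_x|\leq\sigma\rho^p$, then
\begin{equation}\label{m2}
|D^3\cE[R](u,u,v)|\ls\|u\|_\sigma^2+L^\gamma\|u\|_E^2.
\end{equation}
\end{lemma}

Proof: Consider first $|z|\leq\rho$. We regard $W$ as a function of $a\approx\rho^p$ and $d=a-b$,
where $|d|\ls d_0=\rho^{p-1}|z|\ls\min\{|z|,\rho^p\}$. For $r\approx\rho^p$ we have
$|\pa_r^j\Gamma|\ls K\rho^{-pj}$. For $|r|\ls d_0$ we have
$|\pa_r^j\Gamma|\ls d_0^{2-j}|z|^{-2-\al}\ls Kd_0^{-j}$. Since $W$ is $d^2/4$ times an average of $G_h$,
$$
|\pa_a^i\pa_d^jW|\ls K\rho^{-pi}d_0^{2-j}.
$$
A variation $v$ acts as $v\pa_a+(v-\tilde v)\pa_d$, and it multiplies this bound by $C|v|_*$. So the
integrand in \eqref{m1} is at most
$$
C|v_1|_*\cdots|v_l|_*\,K\prod_{i=1,2}\big(|u_i-\tilde u_i|+|z|\rho^{-1}|u_i|\big),
$$
and we use \eqref{moment}. In \eqref{m2} there is an extra factor $\sigma$.

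Now let $|z|\gtrsim\rho$, so that $\bar\rho=\rho+\tilde\rho\ls|z|$. We have
\begin{equation}\label{offG}
G_h(z,a,b)=h^{\al-1}|z|^{-2-\al}\,ab\,\Gamma_1(ha/z,hb/z),
\end{equation}
with $\Gamma_1$ smooth on $\R^2$ and even in each variable. For $|a|,|b|\ls\bar\rho^p$ it follows,
uniformly in $h$, that
\begin{equation}\label{offF}
\bar\rho^{\,p}\,|\pa_z^i\pa_a^j\pa_b^kF|+|\pa_z^i\pa_a^j\pa_b^kW|
\ls h^{\al-1}|z|^{-2-\al-i}\bar\rho^{\,p(4-j-k)}.
\end{equation}
Apart from the factors $|v_i|_*$, the integrand in \eqref{m1} is now bounded by
$\bar\rho^{2p}|z|^{-2-\al}\prod(|u_i|+|\tilde u_i|)$. In \eqref{m2} there is an extra factor
$(L/\bar\rho)^\gamma$. We conclude with
\begin{equation}\label{schur}
\bar\rho^{\,2p-\gamma}|z|^{-2-\al}\ls\min\{|z|^{\de_0-\gamma-1},|z|^{-2-\al}\}\in L^1(\R).
\end{equation}
All the bounds for $W$ hold for $z\pa_zW$ too, which gives the claim on $\cE^\phi$. \qed

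Proof of Theorem \ref{local}: We use the lemma with $L=1$. Then $E=H^s$, and $|\cdot|_*$ is equivalent to
the Lipschitz norm. In \eqref{H} we have $H1-V=\int(\pa_a+\pa_b)F\,dz$. The part of $F$ which is
singular at $z=0$ depends only on $a-b$, so $H1-V$ is bounded. After a change of frame we may take $V$
to be a large constant, and then $\ip{Hv}{v}\approx\|v\|_{H^s}^2$ for all $R$ in a Lipschitz neighborhood of
$R_0$.

Let $\Pi$ be a Fourier truncation, and solve $R_t=\pa_x\Pi(\Phi[R]+g)$ with data $\Pi R_0$. Write
$(\Phi[R]+g)_{jk}=HR_{jk}+B_{jk}$. For $j+k=J\geq5$, the chain rule and \eqref{m1} give
$$
\|B_{jk}\|_{H^{-s}}\leq C(Z_{J-1}),\qquad\|\pa_tB_{J0}\|_{H^{-s}}\leq C(Z_{J-1})Z_J.
$$
The identity $R_{j+1,k}=\Pi(HR_{j,k+1}+B_{j,k+1})$ trades space derivatives for time derivatives, so
$Z_J\leq C(Z_{J-1})(1+\|R_{J0}\|_{H^s})$. With $v=R_{J0}$ and $e=\frac12\ip{Hv}{v}+\ip{B_{J0}}{v}$ we have
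$\ip{Hv+B_{J0}}{v_t}=0$. Therefore
$$
|e'|=\big|\tfrac12\ip{H_tv}{v}+\ip{\pa_tB_{J0}}{v}\big|\leq C(Z_{J-1})(1+|e|),\qquad
|Z_{J-1}'|\leq C(Z_{J-1})(1+|e|)^{1/2}.
$$
By \eqref{m1} each time derivative costs at most two space derivatives, so $Z_5(0)$ is bounded
independently of $\Pi$. For $J=5$ the inequalities close, on an interval which depends on the data only
through $Z_5(0)$ and $\min R_0$. For smooth data and $J>5$ they are linear, by induction, on the same
interval. Compactness gives existence, smoothness and the continuation criterion.

The difference $w$ of two solutions satisfies $w_t=\pa_x\bar Hw$, where $\bar H$ is the average of
$D\Phi$ on the segment joining them. For $V$ large $\bar H$ is coercive, and
$\frac{d}{dt}\ip{\bar Hw}{w}=\ip{\bar H_tw}{w}\ls\ip{\bar Hw}{w}$. Hence $w=0$. \qed


\section{Collision in finite time; the profile}

The main result of the paper is the following.

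\begin{thm}\label{main}
Let $1<\al<2$, $p=2/(3-\al)$, $k\geq3$ and $\ep>0$, and let $\theta_1,\theta_2$ be as in
\eqref{temperature}. There exist $T,C>0$, a positive integer $N$, a polynomial $x_0(t)$ and a positive
solution $f\in C^k(\T\times[0,T))$ of \eqref{contour} such that, for $0\leq t<T$ and $|x|\leq\pi$,
\begin{gather*}
C^{-1}\big((T-t)^N+|x|\big)^p\leq f(x_0(t)+x,t)\leq C\big((T-t)^N+|x|\big)^p,\\
f_{xx}(x_0(t),t)\geq C^{-1}(T-t)^{-N(2-p)},\qquad
\|f\|_{C^1}(t)\leq\ep,\qquad\|f\|_{C^{1,p-1}}(t)\leq C.
\end{gather*}
If $\al>5/3$, then also $\|f\|_{H^2}(t)\leq C$.
\end{thm}

By Theorem \ref{local}, $f$ is the only positive $C^3$ solution with its initial data. The proof takes
the rest of the paper. We reverse time, and look for a solution of \eqref{equation} on $0<t\leq t_0$
which becomes singular as $t\to0$.

We shall see that, for long waves, $\Psi$ is close to
$$
\Psi_0[R]=-R^nR_{xx}-mR^{n-1}R_x^2.
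$$
Let $\Phi_0[R]=R+\Psi_0[R]$. We define an even function $Q(\xi)$ on $\R$ by
$$
Q=\cosh y,\qquad\xi=\int_0^y\cosh^m y'\,dy'.
$$
Then $Q^nQ_\xi^2=Q^2-1$. Differentiating, we get $\Phi_0[Q]=0$ and $Q_{\xi\xi}(0)=1$. From
$|\xi|=\int_1^Qr^m(r^2-1)^{-1/2}dr$ we find a constant $\xi_*$ such that
\begin{equation}\label{asymptotics}
Q(\xi)=\big(m(|\xi|+\xi_*)\big)^p+O(|\xi|^{-p}),\qquad|\xi|\to\infty,
\end{equation}
and the expansion can be differentiated. The functions $Q_L(x)=L^pQ(x/L)$ also satisfy
$\Phi_0[Q_L]=0$.

Let $H_0=D\Phi_0[Q_L]$. In the variable $y$ which corresponds to $\xi=x/L$,
$$
H_0v=-Q^{-m}\pa_y(Q^m\pa_yv)+(1-m-mQ^{-2})v.
$$
It follows that, for any function $b(y)$,
\begin{equation}\label{conjugate}
H_0(bQ^{-m})=\big(-b''+m\tanh y\;b'+(1-m)b\big)Q^{-m}.
\end{equation}
For $L=0$ the profile is the cusp $(m|x|)^p$, and
\begin{equation}\label{euler}
H_0v=(1-m)v-m^2(x^2v_x)_x.
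\end{equation}
The homogeneous solutions of \eqref{euler} are $|x|^{p-1}$ and $|x|^{-p}$.


\section{The approximate solution}

Let $N\geq10$ be an integer, to be fixed in Section \ref{last}. From now on
$$
L=t^N,\qquad I=\lceil(p+\tfrac34)N\rceil,\qquad\mbox{so that}\quad (I+1)/N<p+1<2p.
$$
In this section the constants are independent of $h$.

Let $\cS^\nu$ be the space of functions on $\T\times[0,1]\smallsetminus\{(0,0)\}$, smooth for $t>0$,
whose derivatives with $j\leq I+1$ and $k\geq0$ are continuous and satisfy
\begin{equation}\label{symbol}
|\pa_t^j\pa_x^kv|\leq C_k\,\rho^{\nu-k-j/N}.
\end{equation}
We have $\cS^\nu\cS^{\nu'}\subset\cS^{\nu+\nu'}$, $t\in\cS^{1/N}$ and $\rho\in\cS^1$. We call $R$
\emph{admissible} if $R\in\cS^p$ and $R\gtrsim\rho^p$. Taylor coefficients are always taken in $t$, at
$t=0$ and $x\neq0$. We say that $v$ has \emph{order} $\nu$ if \eqref{symbol} holds at $t=0$ for $j<I$.

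Our first approximation is
$$
A^0=\chi(x)Q_L(x)+1-\chi(x).
$$
It is admissible. For $|x|\ls L$ this follows by scaling. For $|x|\gg L$ we use \eqref{asymptotics}:
the main term $(m(|x|+\xi_*t^N))^p$ is smooth in $t$, and the derivatives of the error are
$O(L^{2p-j/N}|x|^{-p-k})$, with $j/N<2p$.

The distant parts of the front act on the neck through a smooth stream function, and we have to keep
track of its Taylor expansion. To the monomial $t^i(x\chi(x))^jR^l$, with $i<I$ and $l$ odd, we assign
the \emph{weight} $i/N+j+lp$. Let $\cP$ be the span of the monomials of weight at least $p+3\de$. For
$P\in\cP$, $R\in\cS^p$, $v\in\cS^\nu$ and $\nu\geq p$,
\begin{equation}\label{poly}
P[R]\in\cS^{p+3\de},\qquad P[R+v]-P[R]\in\cS^{\nu+3\de}.
\end{equation}
The monomials of smaller weight are $t^iR$ with $i<3\de N$. They will be absorbed in $V$. We set
$$
c[R](t)=\sum_{i<3\de N}\frac{t^i}{i!}\int_\R\pa_t^i\big[\pa_aF(-\tilde x,0,R(\tilde x,t))\big]_{t=0}\,d\tilde x,
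\qquad\widehat\Psi[R]=\Psi[R]-c[R]R.
$$

\begin{lemma}\label{expansion}
Let $R$ be admissible.

(a) $\widehat\Psi[R]-\Psi_0[R]\in\cS^{p+3\de}$.

(b) Let $v\in\cS^\nu$, $\nu\geq p$. There is $P\in\cP$, with weights less than $\nu+3\de$ and coefficients
$O(h^{\al-1})$, such that $D\widehat\Psi[R]v-D\Psi_0[R]v-P[R]$ has order $\nu+3\de$. It depends
continuously on $R$ and $v$. If the Taylor coefficients of $v$ of degree at most $i$ vanish, then
$t^{i+1}$ divides $P$.

(c) Let $t>0$ be fixed and $|\pa_x^kv|\ls\rho^{\nu-k}$ for all $k$, with $-2\leq\nu\leq0$. Then
$$
\big|\pa_x^k\big(D\Psi[R]v-c[R]v-D\Psi_0[R]v\big)\big|\ls\rho^{\nu+3\de-k}.
$$
The constants depend on $R$ and $v$ only through their bounds.
\end{lemma}

Proof: We decompose $\Psi=\Psi^1+\Psi^2+\Psi^3$ by inserting in the integral the cutoffs
$$
\chi(z/\rho),\qquad\chi\big(\tilde x/(20\rho)\big)-\chi(z/\rho),\qquad1-\chi\big(\tilde x/(20\rho)\big).
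$$
A derivative of these in $x$ or $t$ costs $\rho^{-1}$ or $\rho^{-1/N}$. A product of time derivatives
of $\tilde R$, of total order at most $I+1$, is $O(\tilde\rho^{\,p-(I+1)/N})$. The exponent is greater than
$-1$, so we can differentiate under the integral up to $t=0$.

For $\Psi^1$, we fix a point and call $\lambda$ the value of $\rho$ there. We rescale $x$ and $z$ by
$\lambda$, $t$ by $\lambda^{1/N}$, $R$ by $\lambda^p$ and $v$ by $\lambda^\nu$. Then $\Psi^1$ becomes
$\lambda^p$ times the same expression with $h$ replaced by $\epsilon=h\lambda^{p-1}$, where now $R\approx1$
and the derivatives of $R$ and $v$ are bounded. The term $\Gamma(z,a-b)$ of $G$ contributes
$O(\epsilon^{\al-1}|z|^{1-\al})$ to the integrand. For the other term let
$\kappa(z,a)=\Gamma(z,2\epsilon a)/(\varsigma\epsilon^n)$. It satisfies
$$
|\pa_a^j\kappa|\ls\epsilon^{\al-1}|z|^{-2-\al},\qquad\int_\R z^2\kappa(z,a)\,dz=2a^n.
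$$
Taylor's formula gives
$$
\int_{\tilde R}^R\kappa\Big(z,\frac{R+w}2\Big)dw=\kappa(z,R)\Big(zR_x-\frac{z^2}2R_{xx}\Big)
-\frac{z^2}4\pa_a\kappa(z,R)R_x^2+O(\epsilon^{\al-1}|z|^{1-\al}).
$$
The odd term integrates to zero. Removing the cutoff from the even terms costs $O(\epsilon^{\al-1})$.
The integral is therefore $\Psi_0[R]+O(\epsilon^{\al-1})$. The error bounds persist when we differentiate in
$x$, in $t$, or in the direction $v$. As $\epsilon^{\al-1}\leq\lambda^{\de_0}$, we obtain
$\Psi^1-\Psi_0\in\cS^{p+\de_0}$. In (b) and (c), $D\Psi^1v-D\Psi_0v$ satisfies the bounds with
exponent $\nu+\de_0$.

In $\Psi^2$ we have $|z|\approx\rho$ and $\tilde\rho\ls\rho$. By \eqref{offF}, the derivative
$\pa_t^j\pa_x^k$ of the integrand is bounded by
$$
C\rho^{3p-2-\al-k-j/N}\,(\tilde\rho/\rho)^{p-(I+1)/N}.
$$
Since $3p-1-\al=p+\de_0$, this gives $\Psi^2\in\cS^{p+\de_0}$. In the same way
$D\Psi^2v\in\cS^{\nu+\de_0}$ in (b), and the term with $\pa_aF\,v$ is bounded as claimed in (c).
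The term with $\pa_bF\,\tilde v=-G_h\tilde v$ in (c) can be estimated on the whole region
$|z|\gtrsim\rho$. By \eqref{offG}, its $k$-th derivative is at most
$$
C\rho^{p-k}\int_{|z|\gtrsim\rho}\tilde\rho^{\,p+\nu}|z|^{-2-\al}dz\ls\rho^{\nu+\de_0-k}.
$$

In $\Psi^3$ we have $|\tilde x|\geq10\rho\geq2|x|$. We must integrate in $\tilde x$ the three functions
$$
U=F(x-\tilde x,a,\tilde R),\qquad U=\pa_aF(x-\tilde x,a,\tilde R),\qquad
U=\pa_bF(x-\tilde x,a,\tilde R)\,\tilde v
$$
at $a=R(x,t)$, the last one only in case (b). Let $\beta=p$, $0$, $\nu$, respectively. We expand $U$
in $(x,a)$ at $(0,0)$, to a degree larger than $\beta+1$. By \eqref{offF} the remainder contributes an
element of $\cS^{\beta+\de_0}$. The coefficient $U_{jl}(\tilde x,t)$ of $x^ja^l$ satisfies
\begin{equation}\label{Ujl}
|\pa_t^iU_{jl}|\ls h^{\al-1}|\tilde x|^{\beta'+7\de-1-i/N},\qquad\beta'=\beta+3\de-j-lp,
\end{equation}
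for $L\ls|\tilde x|\leq\pi$. On $|\tilde x|\geq\pi$ these derivatives are $O(h^{\al-1})$ in $L^1$.

We subtract from $U_{jl}$ its Taylor terms in $t$ of degree $i<\min\{N\beta',I\}$. If $N\beta'\leq I$,
then Taylor's formula, \eqref{Ujl} and $t\leq\rho^{1/N}$ show that the integral of what is left belongs to
$\cS^{\beta'}$. If $N\beta'>I$, which can occur only for the third function, the Taylor coefficients of
that integral of degree less than $I$ vanish. The subtracted terms are integrable at $\tilde x=0$, by
\eqref{Ujl}. Removing the cutoff from them gives an error in $\cS^{\beta'}$. After multiplication by
$x^jR^l$, all these errors are of the required size. What remains is
$$
\sum_{i<I,\ i/N+j+lp<\beta+3\de}\frac{t^ix^jR^l}{i!}\int_\R\pa_t^iU_{jl}(\tilde x,0)\,d\tilde x.
$$
Here $x$ can be replaced by $x\chi(x)$, since they differ only where $\rho\approx1$. The function $F$ is
odd in $a$. Hence the sum equals $c[R]R$ in the first case, $c[R]$ in the second, and
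$(Dc[R]v)R+P[R]$ with $P\in\cP$ in the third. The properties of $P$ are read from this formula. \qed

\begin{prop}\label{approx}
For $h$ small there is an admissible $A$, with $A-A^0\in\cS^{p+2\de}$ uniformly in $h$, such that
the following holds with $V=1-c[A]$. For small $t>0$ we have $A_t=\pa_x(\Phi[A]-g)$, where $g$ is smooth,
periodic, and
\begin{equation}\label{error}
t^jL^k\|g_{jk}\|_{L^2}\ls L^{p+\frac12+2\de},\qquad j\leq I,\quad k\geq0.
\end{equation}
\end{prop}

Proof: We add an auxiliary term $P\in\cP$ to the equation, and remove it at the end. Let
$$
\cN(A,P)=A+\widehat\Psi[A]+P[A]-\chi(x)\int_0^xA_t,\qquad
e(A,P)=A_t-\pa_x\big(A+\widehat\Psi[A]+P[A]\big).
$$
Then $e=-\pa_x\cN$ for $|x|\leq\frac12$. If $v\in\cS^\nu$ and $\nu\geq p$, the function $\int_0^xv_t$
satisfies \eqref{symbol} for $j\leq I$ with exponent $\nu+1-1/N\geq\nu+3\de$. Here we use $(I+1)/N<p+1$.

Let $\nu_*=p+I+2$, and let $\cP_*\subset\cP$ be the finite dimensional space of weights at most
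$\nu_*+1$. We start from $A=A^0$ and any $P=P^0$ in the unit ball of $\cP_*$. Since $\Phi_0[Q_L]=0$,
Lemma \ref{expansion}(a) shows that $\cN$ has order $p+3\de$.

We make finitely many corrections by the following rule. Suppose that $A-A^0\in\cS^{p+2\de}$, that
$v\in\cS^\nu$ with $p+2\de\leq\nu\leq\nu_*$, and that $A$ and $A+v$ are admissible. We integrate Lemma
\ref{expansion}(b) along the segment from $A$ to $A+v$ and use \eqref{poly}. This gives $P'\in\cP_*$, of
size $O(h^{\al-1})$, such that
\begin{equation}\label{update}
\cN(A+v,P-P')-\cN(A,P)-D\Phi_0[A^0]v\quad\mbox{has order }\nu+2\de.
\end{equation}
We then replace $(A,P)$ by $(A+v,P-P')$. Each correction has the form
\begin{equation}\label{realize}
v=\chi(x/r_1)\chi(t/r_2)\big(1-\chi(x/L)\big)\sum_{j\leq I}t^jv_j(x),\qquad
|\pa_x^kv_j|\ls|x|^{\nu-k-j/N},
\end{equation}
possibly without the first factor. Such a function is in $\cS^\nu$.

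\emph{Step 1: raising the order.} Suppose that $\cN$ has order $\nu\in[p+3\de,\nu_*)$. Choose
$\nu'\in(\nu-\de,\nu)$ such that no number $\nu'-j/N$ equals $p-1$ or $-p$. On $0<|x|\leq\frac12$ we
solve $D\Phi_0[A^0]v=-\cN$ for the Taylor coefficients of degree $j<I$. The system is triangular, with
\eqref{euler} on the diagonal. We use variation of constants on each side of the origin,
integrating from $0$ when the power involved is integrable there and from $\pm\frac12$ otherwise. This
gives $|\pa_x^kv_j|\ls|x|^{\nu'-k-j/N}$.

Define $v$ by \eqref{realize}. Since $\nu'>p$, we can make $|v|/\rho^p$ as small as we wish by taking
$r_1$ and $r_2$ small. So $A+v$ is admissible. By \eqref{update}, the new $\cN$ has order $\nu+\de$. After
finitely many steps it has order $\nu_*$.

\emph{Step 2: removing the Taylor coefficients.} Let $e_j$ be the Taylor coefficients of $e$. Suppose
that, for some $0\leq i<I$, $\cN$ has order $\nu_*-i$ and $e_j=0$ for $j<i$. Take
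$$
v=-\chi(t/r_2)\big(1-\chi(x/L)\big)\frac{t^{i+1}}{i+1}\,e_i(x)\in\cS^{\nu_*-i-1}.
$$
As $|v|\ls r_2\rho^p$, the function $A+v$ is admissible for $r_2$ small. The Taylor coefficients of
degree at most $i$ of $A+\widehat\Psi[A]+P[A]$ do not change, because $t^{i+1}$ divides $v$ and $P'$.
Thus the new $e$ has $e_j=0$ for $j\leq i$. By \eqref{update}, the new $\cN$ has order $\nu_*-i-1$.

After $I$ steps $e_j=0$ for all $j<I$, and $\cN$ has order $p+2$. The Taylor coefficients of $\cN$ of
degree less than $I$ are then locally constant on $0<|x|\leq\frac12$, and they tend to zero at the
origin. So they vanish there.

\emph{Step 3: removing $P$.} The exponents, the cutoffs and all the bounds above can be chosen
independently of $h$ and $P^0$. The final polynomial is $P^0-\Sigma(P^0)$, where $\Sigma(P^0)$ is the sum
of the terms $P'$. The map $\Sigma$ is continuous and $O(h^{\al-1})$. For $h$ small it sends the unit ball of
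$\cP_*$ into itself, and by Brouwer's theorem it has a fixed point. With this choice the final $P$ is zero.
Note that $A+\widehat\Psi[A]=\Phi[A]$ when $V=1-c[A]$.

\emph{Step 4: the error.} Let $\bar A(t)$ be the mean of $A$. Then $\bar A'$ is the mean of
$e+\pa_x(\chi(2x)\cN)$. This function vanishes for $|x|\leq\frac14$, is of class $C^I$ in $t$, and has
zero Taylor coefficients of degree less than $I$. Hence $\bar A(t)-\bar A(0)$ is $O(t^{I+1})$ and belongs
to $\cS^{p+3/4}$. We subtract it from $A$, after multiplying it by a cutoff $\chi(t/r_2)$. The Taylor
coefficients of $A$ of degree at most $I$ are unchanged, and now $A_t$ has mean zero for small $t$. So
$$
g=\Phi[A]-\int_0^xA_t
$$
is periodic. We have $\pa_xg=-e$, and $g=\cN$ near $x=0$. Therefore the Taylor coefficients of $g$ of
degree less than $I$ vanish for all $x\neq0$.

By Lemma \ref{expansion}(a) and $A-A^0\in\cS^{p+2\de}$, the function $g$ satisfies \eqref{symbol} with
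$\nu=p+2\de$ for $j\leq I$. We use this directly for $|x|\leq L$, and together with Taylor's formula for
$|x|\geq L$. In both cases
$$
t^jL^k|g_{jk}|\ls\rho^{p+2\de}(L/\rho)^{I/N}.
$$
Since $I/N>p+\frac12+2\de$, this implies \eqref{error}. \qed


\section{The linearized operator}

We fix $h$, $A$ and $V$ as in Proposition \ref{approx}. In this section we show that $H$ is coercive up
to a weak norm, and that its commutator with a suitable vector field is positive at the neck.

We have $p<1+\al/2$, because $(2+\al)(3-\al)>4$. We choose $0<\mu<m/4$, depending only on $\al$ and
small enough for \eqref{K0} below, such that
$$
q=\frac1{m-2\mu}<1+\frac\al2,\qquad\gamma=p\mu\leq\de.
$$
This is the value of $\gamma$ used in $\sigma=(L/\rho)^\gamma$. Let $M=2/\gamma$ and $\ell=Lt^{-M}$, and
assume that $N\gamma\geq M+2$. Then
\begin{equation}\label{small}
L^\gamma\leq t^2,\qquad L^\de t^{-M}\leq t^2,\qquad\ell\leq t^2,\qquad
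\sigma\ls t^2\ \mbox{ where }\rho\gtrsim\ell.
\end{equation}
With $y=y(x/L)$ as before, we define
$$
\phi(x,t)=\chi(x/\ell)\,L\,\Theta(y)\cosh^my,\qquad\Theta(y)=\frac{\sinh\mu y}{\mu\cosh^2\mu y}.
$$
Since $\cosh y\approx(\rho/L)^p$, we have $1/\cosh\mu y\approx\sigma$ and
\begin{equation}\label{phi}
|\pa_x^k\phi|\ls\sigma\rho^{1-k},\qquad|\phi|+\rho|\phi_x|+t|\phi_t|\ls\ell.
\end{equation}

\begin{prop}\label{linear}
Let $R=A+w$ be smooth, with $|w|_*+L|w_x|_*\ls L^\de$, and let $H=D\Phi[R]$. There are $c,C>0$ such
that, for small $t$ and all smooth $u$,
\begin{align}
\ip{Hu}{u}&\geq c\|u\|_E^2-C\|u\|_{H^{-2}}^2,\label{garding}\\
2\ip{(\phi u)_x}{Hu}&\geq c\|u\|_\sigma^2-Ct^2\|u\|_E^2.\label{kato}
\end{align}
\end{prop}

Proof: We first reduce to $w=0$. For \eqref{garding} this follows from \eqref{m1}. For \eqref{kato},
an integration by parts gives $D\cE[R](\phi R_x)=-\cE^\phi[R]$. Differentiating twice in the
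direction $u$, we get
$$
2\ip{(\phi u)_x}{Hu}=V\!\int\phi_xu^2+2D^2\cE[R](\phi_xu,u)-D^3\cE[R](u,u,\phi R_x)-D^2\cE^\phi[R](u,u).
$$
By Lemma \ref{multi}, \eqref{multiplier} and \eqref{phi}, replacing $R$ by $A$ changes this by at most
$$
C(|w|_*+\ell|w_x|_*)\|u\|_E^2\ls t^2\|u\|_E^2.
$$

So let $R=A$. As $V+c[A]=1$ and $A-A^0\in\cS^{p+2\de}$, Lemma \ref{expansion}(c) gives, for $v$ as
in that statement,
\begin{equation}\label{HH0}
\big|\pa_x^k\big(Hv-D\Phi_0[A^0]v\big)\big|\ls\rho^{\nu+2\de-k}.
\end{equation}
We use the ground state representation. If $\mathcal{T}u=\int S\,(u-\tilde u)\,dz+Uu$ with a symmetric
kernel $S(x,\tilde x)$, and if $\omega>0$, then
\begin{equation}\label{ground}
\ip{\mathcal{T}u}{u}=\frac12\iint S\,\omega\tilde\omega\Big(\frac u\omega-\frac{\tilde u}{\tilde\omega}\Big)^2
+\int\frac{\mathcal{T}\omega}{\omega}\,u^2.
\end{equation}
We take $\omega=(A^0)^{-m}\approx\rho^{-1}$.

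By \eqref{conjugate} and \eqref{HH0}, $H\omega/\omega=1-m+O(\rho^{2\de})$. The kernel in \eqref{H} is
positive, so $\ip{Hu}{u}\geq\int(1-m-C\rho^{2\de})u^2$. On the other hand $H1$ is bounded by
\eqref{HH0}, and $G_h\gtrsim K$ for $|z|\leq\rho$, so $\ip{Hu}{u}\geq c\|u\|_E^2-C\|u\|_{L^2}^2$. A convex
combination of the two inequalities gives
$$
\ip{Hu}{u}\geq c\|u\|_E^2-C\int_{|x|\geq r}u^2
$$
for a fixed $r>0$. Interpolating between $H^s$ and $H^{-2}$ away from the origin, we obtain
\eqref{garding}.

The left side of \eqref{kato} is $\ip{\cK u}{u}$, where $\cK u=H(\phi u)_x-\phi(Hu)_x$. Let
$Y=\phi\,\pa_x+\tilde\phi\,\pa_{\tilde x}$, acting on functions of $(x,\tilde x)$. The product of
$u-\tilde u$ and the difference of the values of $(\phi u)_x$ at $x$ and $\tilde x$ equals
$$
\tfrac12(Y+\phi_x+\tilde\phi_x)(u-\tilde u)^2+\tfrac12(\phi_x-\tilde\phi_x)(u^2-\tilde u^2).
$$
Integrating by parts, we see that $\cK$ has the form required in \eqref{ground}, with
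$$
S=-Y\big[G_h(x-\tilde x,A,\tilde A)\big].
$$
We call $I_1$ and $I_2$ the two terms on the right of \eqref{ground}.

We begin with $I_2$. For $|x|\leq\ell/2$ we have $\phi_x=\Theta'+m\Theta\tanh y$ and
$\phi\,\pa_xQ_L/Q_L=\Theta\tanh y$. Moreover
$$
\Theta'=\frac{1-2\tanh^2\mu y}{\cosh\mu y}\geq\frac1{\cosh\mu y}-2\mu\,\Theta\tanh y,\qquad
|\Theta''|\leq5\mu^2|\Theta|,\qquad|\Theta'''|\leq\frac{C\mu^2}{\cosh\mu y},
$$
with an absolute constant $C$. Therefore
\begin{equation}\label{slope}
\phi_x\geq\frac1{\cosh\mu y}+(m-2\mu)\Theta\tanh y,\qquad\phi_x\approx\sigma,\qquad
\frac{\phi\,\pa_xQ_L}{Q_L}\leq q\,\phi_x.
\end{equation}
In this region $(\phi\omega)_x=\Theta'\omega$. For $\mu$ small, \eqref{conjugate} yields
\begin{equation}\label{K0}
\frac{H_0(\phi\omega)_x-\phi(H_0\omega)_x}{\omega}=(1-m)\phi_x-\Theta'''+m\Theta''\tanh y
\geq\frac{1-m}2\,\phi_x.
\end{equation}
For $|x|\geq\ell/2$ the corresponding expression with $D\Phi_0[A^0]$ is $O(\sigma)=O(t^2)$. We apply
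\eqref{HH0} to $\omega$, with $\nu=-1$, and to $L^{-\gamma}(\phi\omega)_x$, with $\nu=-1-\gamma$. Passing to
$H$ then costs $O(\sigma\rho^{2\de})=O(L^\gamma)$. Thus
$$
I_2\geq c\int\sigma u^2-Ct^2\|u\|_{L^2}^2.
$$

For a small constant $\vartheta>0$ we write $I_1=J_1+J_2+J_3$, according to the regions
$$
\{|z|\leq\vartheta\rho,\ |x|\leq\ell/4\},\qquad\{|z|\leq\vartheta\rho,\ |x|>\ell/4\},\qquad
\{|z|>\vartheta\rho\}.
$$
For $|z|\leq\vartheta\rho$, the quotient $(A-\tilde A)/z$ is $O(\rho^{p-1})$ and its $Y$ derivative is
$O(\sigma\rho^{p-1})$. Hence
$$
\big|Y\Gamma(z,h(A-\tilde A))\big|\ls\sigma\rho^{2p-2}|z|^{-\al}\ls(\rho^{2p-2}+\vartheta^2)\,\sigma K.
$$
For the other part of $G$ let $r=h(A+\tilde A)$. Then $\Gamma(z,r)\approx K$. By homogeneity
$-z\Gamma_z=\al\Gamma+r\Gamma_r$, and by concavity in $r^2$ we have $0\leq r\Gamma_r\leq2\Gamma$. Also
$Yz/z=\phi_x+O(\vartheta\sigma)$ and $Yr/r=\phi A_x/A+O(\vartheta\sigma)$. It follows that
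$$
-Y\Gamma(z,r)=\al\phi_x\Gamma-\Big(\frac{\phi A_x}{A}-\phi_x\Big)r\Gamma_r+O(\vartheta\sigma K).
$$
In particular $|S|\ls\sigma K$, and $|J_2|\ls t^2\|u\|_E^2$ by \eqref{small} and \eqref{moment}.

In the region of $J_1$ we can use \eqref{slope}, and we get
$$
-Y\Gamma(z,r)\geq(\al+2-2q)\phi_x\Gamma-C(\vartheta+\rho^{2\de})\sigma K.
$$
Here $\al+2-2q>0$ and $\rho\ls\ell$. Taking first $\vartheta$ and then $t$ small, we find $S\approx\sigma K$
in this region. We also have there
$$
\omega\tilde\omega\Big(\frac u\omega-\frac{\tilde u}{\tilde\omega}\Big)^2\geq
c(u-\tilde u)^2-C\frac{z^2}{\rho^2}u^2.
$$
So $J_1\geq0$ and, by \eqref{moment}, the integral of $\sigma K(u-\tilde u)^2$ over the region is at most
$C(J_1+\int\sigma u^2)$.

In the region of $J_3$, \eqref{offG} gives
$|S|\ls(\sigma+\tilde\sigma)\rho^p\tilde\rho^{\,p}|z|^{-2-\al}$. Since $\gamma<p-1$, the integrand is bounded by
$$
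C(\sigma+\tilde\sigma)(\rho\tilde\rho)^{p-1}\bar\rho^{\,2}|z|^{-2-\al}(u^2+\tilde u^2)
\ls L^\gamma\bar\rho^{\,2p-\gamma}|z|^{-2-\al}(u^2+\tilde u^2).
$$
Then \eqref{schur} shows that $|J_3|\ls t^2\|u\|_{L^2}^2$. For the same reasons, the parts of
$\|u\|_\sigma^2$ which come from the regions of $J_2$ and $J_3$ are $O(t^2\|u\|_E^2)$. Adding the
estimates we obtain \eqref{kato}. \qed


\section{Energy estimates; end of the proof}\label{last}

Proof of Theorem \ref{main}: Let $J=k+2\geq5$. From here on $k$ is again a running index. We fix an
integer $N\geq(J+2)(M+2)/\gamma$. This is possible because $M$ and $\gamma$ depend only on $\al$. Then we
fix $h$ small, and take $A$, $V$, $g$ from Proposition \ref{approx}.

For small $\tau>0$ let $\zeta(t)=1-\chi(t/\tau)$, so that $|\pa_t^j\zeta|\ls t^{-j}$. By Theorem
\ref{local} we can solve
$$
R_t=\pa_x\big(\Phi[R]-(1-\zeta)g\big),\qquad R(\tau/4)=A(\tau/4).
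$$
For $t\geq\tau$ this is \eqref{equation}. The difference $w=R-A$ vanishes for $t\leq\tau/2$ and satisfies
\begin{equation}\label{w}
w_t=\pa_x\big(\Phi[R]-\Phi[A]+\zeta g\big).
\end{equation}
We set
$$
X_{jk}=t^jL^k\|w_{jk}\|_E,\qquad\eta=L^{p+\frac12+2\de},\qquad Y_{jk}=\eta+\sum X_{j'k'},
$$
where the sum is over $j'\leq j$, $k'\leq k$, $(j',k')\neq(j,k)$. We shall prove that
\begin{equation}\label{bootstrap}
\sum_{j+k\leq J}X_{jk}\leq L^{p+\frac12+\de}
\end{equation}
up to a time $t_0$ independent of $\tau$. We assume \eqref{bootstrap} on an interval starting at $\tau/4$,
and improve it. No constant below depends on $\tau$.

We have $\|v\|_{L^\infty}^2\ls L^{-1}(\|v\|_{L^2}^2+\|Lv_x\|_{L^2}^2)$ and $\rho\geq L$. Hence, for
$j+k\leq J-2$,
\begin{equation}\label{pointwise}
t^jL^k\big(\|w_{jk}\|_{L^\infty}+L\|w_{j,k+1}\|_{L^\infty}\big)\ls L^{p+\de},\qquad
t^jL^k|w_{jk}|_*\ls L^\de.
\end{equation}
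In particular $R\approx\rho^p$, and Proposition \ref{linear} applies to $H=D\Phi[R]$. Also
$t^jL^k|A_{jk}|_*\ls1$ for $j\leq J+1$.

We define $B_{jk}$ by
$$
\big(\Phi[R]-\Phi[A]+\zeta g\big)_{jk}=Hw_{jk}+B_{jk}.
$$
Thus $B_{00}=\zeta g-\int_0^1\lambda\,D^2\Psi[A+\lambda w](w,w)\,d\lambda$. For $(j,k)\neq(0,0)$, the chain
rule shows that $B_{jk}$ is a linear combination of $(\zeta g)_{jk}$, of terms $V^{(i)}w_{j-i,k}$ with
$i\geq1$, and of averages in $\lambda\in[0,1]$ of terms
$$
D^l\Psi[A+\lambda w](v_1,\dots,v_l),\qquad l\geq2.
$$
Each $v_i$ is a derivative, possibly of order zero, of $A$ or of $w$. At least one comes from $w$, none is
$w_{jk}$, and the orders add up to $(j,k)$. In \eqref{m1} we put the highest derivative of $w$ in $E$ and
the other factors in $|\cdot|_*$. This is allowed by \eqref{pointwise}, even after one more
differentiation, because $(J+1)/2\leq J-2$. Together with \eqref{error} it gives
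\begin{equation}\label{B}
t^jL^k\|B_{jk}\|_{E^*}\ls Y_{jk}+L^\de X_{jk},\qquad j+k\leq J.
\end{equation}

\emph{Space derivatives.} By \eqref{garding}, $\|v\|_E\ls\|Hv\|_{E^*}+\|v\|_{H^{-2}}$. By \eqref{w},
$Hw_{j,k+1}=w_{j+1,k}-B_{j,k+1}$. Therefore
\begin{equation}\label{elliptic}
X_{j,k+1}\ls\frac Lt\,X_{j+1,k}+Y_{j,k+1},\qquad j+k<J.
\end{equation}
Induction on $j+k$, and then on $k$, yields
\begin{equation}\label{reduce}
\sum_{j+k\leq J}X_{jk}\ls\eta+\sum_{j\leq J}X_{j0}.
\end{equation}

\emph{Time derivatives.} Fix $j\leq J$, and write $u=w_{j0}$ and $B=B_{j0}$, so that
$u_t=\pa_x(Hu+B)$. If $j\geq1$, the derivative $B_x$ involves only $w_{j'0}$ and $w_{j'1}$ with $j'<j$, and
we bound the latter by \eqref{elliptic}. If $j=0$, we put $w_x$ in $|\cdot|_*$. In both cases
\begin{equation}\label{Bx}
\|B\|_{E^*}+L\|B_x\|_{E^*}\ls t^{-j}Y_{j0}+L^\de\|u\|_E.
\end{equation}

Next we consider $H_tu$ and $B_t$. The terms which do not contain $u$ are $O(t^{-j-1}Y_{j0})$ in $E^*$.
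Those which contain $u$ and a further factor $w$ or $w_t$ are $O(L^\de t^{-1}\|u\|_E)$. The remaining ones are
multiples of $V'u$ and of $D^2\Psi[A+\lambda w](A_t,u)$. By \eqref{asymptotics},
$$
|A^0_t|+\rho|A^0_{tx}|\ls t^{-1}L\rho^{p-1}\leq t^{-1}\sigma\rho^p.
$$
Moreover $|A_t-A_t^0|_*\ls1$, because $2\de\geq1/N$. Using \eqref{m2} and \eqref{small} we obtain
\begin{equation}\label{Ht}
|\ip{H_tu}{u}|+|\ip{B_t}{u}|\leq\frac{C_1}t\|u\|_\sigma^2+C\|u\|_E^2+Ct^{-j-1}Y_{j0}\|u\|_E.
\end{equation}
The first term on the right would cause the loss of an uncontrolled power of $L$. We absorb it by means
of \eqref{kato}. For large constants $\Lambda_1$ and $\Lambda_2$ let
$$
\mathcal{F}=\frac12\ip{Hu}{u}+\ip{B}{u}+\Lambda_1\|u\|_{H^{-2}}^2+\frac{\Lambda_2}t\int\phi\,u^2.
$$
We have $|\phi|/t\ls t$. By \eqref{garding} and \eqref{Bx}, for $\Lambda_1$ large and $t$ small,
\begin{equation}\label{coercive}
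\mathcal{F}\geq c\|u\|_E^2-C(t^{-j}Y_{j0})^2.
\end{equation}

Since $\ip{Hu+B}{u_t}=0$, the derivative of the first two terms of $\mathcal{F}$ is
$\frac12\ip{H_tu}{u}+\ip{B_t}{u}$, which is bounded in \eqref{Ht}. For the third term we use
$\|u_t\|_{H^{-2}}\ls\|Hu+B\|_{E^*}$. For the last one,
$$
\frac d{dt}\Big(\frac1t\int\phi\,u^2\Big)=-\frac2t\ip{(\phi u)_x}{Hu}+\frac2t\ip{\phi u}{B_x}
+\int\Big(\frac\phi t\Big)_tu^2.
$$
By \eqref{multiplier} and \eqref{phi}, $\|\phi u\|_E\ls Lt^{-M}\|u\|_E$. Then \eqref{kato}, \eqref{Bx} and
\eqref{small} bound the right side by
$$
-\frac ct\|u\|_\sigma^2+C\|u\|_E^2+Ct^{-j-1-M}Y_{j0}\|u\|_E.
$$
Choosing $\Lambda_2\geq C_1/c$, we arrive at
\begin{equation}\label{energy}
\frac{d}{dt}\mathcal{F}\ls\|u\|_E^2+\big(t^{-j-1-M}Y_{j0}\big)^2.
\end{equation}

We claim that $X_{j0}\ls t^{-(j+1)(M+1)}\eta$. If this holds for smaller indices, then
$Y_{j0}\ls t^{-j(M+1)}\eta$. The function $t^{-j-(j+1)(M+1)}\eta$ is a positive power of $t$, and
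$\mathcal{F}$ vanishes initially. So the claim follows from \eqref{coercive}, \eqref{energy} and
Gronwall's inequality. By \eqref{reduce} and the choice of $N$,
$$
\sum_{j+k\leq J}X_{jk}\leq Ct^{-(J+1)(M+1)}L^{p+\frac12+2\de}\leq Ct\,L^{p+\frac12+\de}.
$$
This improves \eqref{bootstrap} if $t_0$ is small. While \eqref{bootstrap} holds, $Z_5$ and $1/\min R$ are
bounded for fixed $\tau$. By Theorem \ref{local}, the solution exists and satisfies \eqref{bootstrap} on
$[\tau/4,t_0]$.

\emph{The limit.} On compact subsets of $t>0$, the derivatives of $R$ of order at most $J-1$ are bounded
independently of $\tau$. Along a sequence $\tau\to0$ we get a solution
$R=A+w\in C^{J-2}(\T\times(0,t_0])$ of \eqref{equation}, with
$$
\|\pa_x^iw\|_{L^\infty}\ls L^{p-i+\de}\quad(i=0,1,2),\qquad\|w_{xx}\|_{L^2}\leq L^{p-\frac32+\de}.
$$
Hence $R\approx(t^N+|x|)^p$ and $R_{xx}(0,t)=L^{p-2}(1+O(L^\de))$. These bounds and
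$|A_{xx}|\ls|x|^{p-2}$ show that $R$ is bounded in $C^{1,p-1}$. They also show that $R$ is bounded in $H^2$
when $p>3/2$, that is, when $\al>5/3$.

The $C^1$ norm of $A$ is bounded independently of $h$. So $\|hR\|_{C^1}\leq\ep$ if $h$, and then $t_0$, are
small. Finally we reverse $x$ and $t$, and undo the change of frame and the scaling which led to
\eqref{equation}. This gives the solution $f$ of Theorem \ref{main}. \qed


\end{document}
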